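\documentclass[11pt]{amsart}

\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subs}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\D}{\mathscr D}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\title{The Bernstein-Sato polynomial of an ideal is local on its blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bernstein-Sato polynomial of any ideal is the least common multiple of the $b$-functions of single functions on the charts of its blow-up. This gives formulas for powers, for truncations, and for ideals whose blow-up is a log resolution. As the main application, we determine all roots for every invariant ideal on every multiplicity-free space. For products of determinantal or Pfaffian ideals the answer is a closed formula.
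\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fa=(f_1,\ldots,f_r)$ be an ideal on a smooth irreducible affine complex variety $X$, with all $f_i\neq0$. Budur, Musta\c t\u a and Saito \cite{BMS06a} attached to $\fa$ its Bernstein-Sato polynomial $b_{\fa}(s)$; we recall the definition in \ref{defideal}. For $r=1$ it is given by the classical equation $b(s)f^s\in\D_X[s]f^{s+1}$. For $r>1$ it is much harder to handle, and its full set of roots is known for few families of ideals.

In this paper, we reduce every ideal to the case of one function, at the cost of a singular ambient variety.

By a \emph{triple} $(Y,f,\omega)$ we mean an irreducible affine variety $Y$, a nonzero $f\in\OO(Y)$ such that $Y_f=\{f\neq0\}$ is smooth, and a nowhere vanishing top-degree form $\omega$ on $Y_f$. Embed $Y$ as a closed subvariety of a smooth affine variety $W$. Then $\omega f^s$ defines a section $\mathbf m$ of a right $\D_W[s]$-module; see \ref{deftriple}. Let $b_{Y,f,\omega}(s)$ be the monic polynomial of least degree with
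\begin{equation}\label{eqtriple}
b_{Y,f,\omega}(s)\,\mathbf m\in\mathbf mf\cdot\D_W[s].
\end{equation}
Since $b_\fa$ is local on $X$, we may assume that $X$ has a nowhere vanishing top-degree form.

\begin{theorem}\label{ThmA}
Let $\omega$ be a nowhere vanishing top-degree form on $X$, and let
\[
Y_i=\Spec\OO(X)[f_1/f_i,\ldots,f_r/f_i],\qquad 1\leq i\leq r,
\]
be the charts of the blow-up of $\fa$. Then
\[
b_{\fa}(s)=\lcm_{1\leq i\leq r}\,b_{Y_i,f_i,\omega}(s).
\]
\end{theorem}

The blow-up is not normalized, and the equality includes multiplicities. We list some consequences. For positive integers $N,\nu$, put
\[
\beta_{N,\nu}(s):=\prod_{j=0}^{N-1}\Bigl(s+\frac{\nu+j}{N}\Bigr).
\]

\begin{theorem}\label{ThmB}
\leavevmode
\begin{enumerate}
\item Suppose that the blow-up $B$ of $\fa$ is smooth and that $\fa\OO_B$ defines a simple normal crossing divisor $\sum_iN_iE_i$. Write $K_{B/X}=\sum_i(\nu_i-1)E_i$. Then $b_\fa(s)$ is the least common multiple of the products $\prod_{i\in I}\beta_{N_i,\nu_i}(s)$, where $\bigcap_{i\in I}E_i\neq\emptyset$.
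\item For every $\fa$ and $k\geq1$, the polynomial $b_{\fa^k}(s)$ is divisible by each of $b_\fa(ks),\ldots,b_\fa(ks+k-1)$ and divides their product. Hence its roots are exactly the numbers $(\alpha-j)/k$ with $b_\fa(\alpha)=0$ and $0\leq j<k$.
\item If $\fa^k=\mathfrak b^k$ for all $k\gg0$, then $b_\fa=b_{\mathfrak b}$. Thus $b_\fa$ depends only on the Ratliff-Rush closure of $\fa$.
\item Let $I\subset\mathbb C[x_1,\ldots,x_n]$ be a nonzero homogeneous ideal generated in degrees less than $d$, and let $\widetilde I$ be its ideal sheaf on $\mathbb P^{n-1}$. Then $b_{I_{\geq d}}(s)=\beta_{d,n}(s)\,b_{\widetilde I}(s)$.
\end{enumerate}
\end{theorem}

Our main application concerns invariant ideals. Let $G$ be a connected reductive group, with a fixed maximal torus and Borel subgroup. Let $X$ be a \emph{multiplicity-free space}: a finite-dimensional $G$-module such that $\mathbb C[X]=\bigoplus_{\lambda\in\Lambda}V_\lambda$ is a sum of pairwise non-isomorphic irreducible modules. Let $h_\lambda\in V_\lambda$ be a highest weight vector, and let $\kappa$ be the sum of the weights of $X^*$. For a nonzero $G$-stable ideal $\fa$, set
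\[
\Gamma:=\{(\lambda,d)\in\Lambda\times\mathbb Z\mid h_\lambda\in\fa^d\},\qquad
\mathcal P:=\{\mu/e\mid(\mu,e)\in\Gamma,\ e>0\},
\]
where $\fa^d=\mathbb C[X]$ for $d\leq0$. Then $\mathcal P$ is a rational polyhedron, the Newton polyhedron of $\fa$.

Given a nonempty face $Q$ of $\mathcal P$, choose $(\mu,e)\in\Gamma$ with $e>0$ and $\mu/e$ in the relative interior of $Q$. Let $P_Q\subset G$ be the stabilizer of the line $\mathbb Ch_\mu$, and let $2\rho_Q$ be the sum of the roots of its unipotent radical. Call $Q$ \emph{admissible} if $P_Q$ acts transitively on $\{h_\mu\neq0\}$. Set
\[
M_Q:=\Gamma-\mathbb N\cdot(\mu,e),\qquad \kappa_Q:=\kappa+2\rho_Q.
\]
None of this depends on the choice of $(\mu,e)$.

\begin{theorem}\label{ThmC}
Let $\fa$ be a nonzero $G$-stable ideal on a multiplicity-free space. A rational number $s_0$ is a root of $b_\fa(s)$ if and only if there are an admissible face $Q$ of $\mathcal P$ and $(\lambda,d)\in M_Q$ such that
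\begin{enumerate}
\item $(\lambda,d+1)\notin M_Q$;
\item $(\lambda+\kappa_Q,\,d-s_0)$ lies in the linear span of $Q\times\{1\}$.
\end{enumerate}
\end{theorem}

For the diagonal torus acting on $\mathbb C^n$, the admissible faces are those contained in no coordinate hyperplane, and we recover the description of the roots for monomial ideals in \cite{BMS06b}.

Now let $X$ be one of the following spaces:
\begin{enumerate}
\item[(a)] $n\times m$ matrices, $n\leq m$, with $G=\mathrm{GL}_n\times\mathrm{GL}_m$;
\item[(b)] symmetric $n\times n$ matrices, with $G=\mathrm{GL}_n$;
\item[(c)] skew-symmetric $m\times m$ matrices, with $G=\mathrm{GL}_m$ and $n=\lfloor m/2\rfloor$.
\end{enumerate}
For $1\leq i\leq n$, let $I_i$ be the ideal of $i\times i$ minors in (a) and (b), and of $2i\times2i$ Pfaffians in (c). Its codimension $c_i$ is, respectively,
\[
(m-i+1)(n-i+1),\qquad\binom{n-i+2}{2},\qquad\binom{m-2i+2}{2}.
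\]
In each case $\Lambda$ is identified with the set of partitions $\sigma=(\sigma_1\geq\cdots\geq\sigma_n\geq0)$. We put $\sigma_{n+1}=0$.

\begin{theorem}\label{ThmD}
Let $\sigma\neq0$ be a partition, $D_\sigma:=\prod_{i=1}^nI_i^{\sigma_i-\sigma_{i+1}}$ and $N_i:=\sigma_i+\cdots+\sigma_n$. Put $e_i:=n-i+1$ if $\sigma_i=\sigma_n$, and $e_i:=1$ otherwise. Then the set of roots of $b_{D_\sigma}(s)$ is
\[
\Bigl\{-\frac{c_i+j}{N_i}\ \Bigm|\ 1\leq i\leq n,\quad 0\leq j<N_i,\quad e_i\text{ divides }j\Bigr\}.
\]
In case \textup{(a)}, the ideal generated by $V_\sigma$ has the same Bernstein-Sato polynomial as $D_\sigma$.
\end{theorem}

Budur posed the problem of computing $b_{I_p}$ in case (a). It was solved for maximal minors, and for sub-maximal Pfaffians of odd size, in \cite{LRWW17}, whose authors knew no conjectural formula for the other $p$. Shi and Zuo \cite{SZ26} recently showed, by reduction modulo primes, that the numbers $-c_i/(p-i+1)$ are roots of $b_{I_p}$ in cases (a) and (c). This proves the strong monodromy conjecture for those ideals. These are the roots with $j=0$ for $\sigma=(1^p)$. For $m=n=3$ and $p=2$, Theorem \ref{ThmD} gives $-4,-\frac92,-5$, in agreement with Oaku's computation quoted in \cite{LRWW17}.

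Theorem \ref{ThmA} also has antecedents. Resolutions give upper bounds for the set of roots \cite{Kas76,Lic89}. Verdier monodromy, which sees the roots modulo $\mathbb Z$, was studied on the blow-up in \cite{VPV10}. Our $b_{Y,f,\omega}$ is the usual $b$-function of a section of a holonomic module, and is close to the $b$-functions on singular varieties of Dirks \cite{Dir25}. In the proof we discard factors $s-j$ with $j\geq0$ because the roots are negative. Xu and Zuo \cite{XZ26} use the same device for the multiplicative Thom-Sebastiani formula.

\begin{remark}
Theorems \ref{ThmC} and \ref{ThmD} determine the roots but not their multiplicities. We do not prove the strong monodromy conjecture for general ideals.
\end{remark}

\section{Preliminaries}

All $\D$-modules are right modules, and on affine varieties we identify sheaves with their global sections. A vector field $\xi$ acts on top-degree forms by $\eta\cdot\xi=-\Lie_\xi\eta$. We refer to \cite{HTT08} for direct images and Kashiwara's equivalence.

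\begin{subs}\label{defideal}{\bf The $b$-function of an ideal.}
Let $\iota:X\to X\times\mathbb A^r$ be the graph of $(f_1,\ldots,f_r)$, let $t_1,\ldots,t_r$ be the coordinates of $\mathbb A^r$, and put $\D:=\D_{X\times\mathbb A^r}$. Grade $\D$ by $\deg t_i=1$, $\deg\partial_{t_i}=-1$ and $\deg\D_X=0$. Let $V^k\D$ be the sum of the pieces of degree at least $k$. Put
\[
\delta:=\omega\otimes1\in\iota_+\omega_X,\qquad\theta:=\sum_it_i\partial_{t_i}.
\]
In terms of right modules, the definition in \cite{BMS06a} says that for $b\in\mathbb C[s]$,
\begin{equation}\label{BMS}
b_\fa\mid b\iff\delta\, b(\theta)\in\delta\cdot V^1\D.
\end{equation}
By \cite{BMS06a}, $b_\fa$ is independent of the generators and its roots are negative rational numbers. On a variety that is not affine, one takes the least common multiple over an affine cover.
\end{subs}

\begin{subs}\label{deftriple}{\bf The $b$-function of a triple.}
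Let $(Y,f,\omega)$ be a triple, and let $Y\subset W$ be a closed embedding with $W$ smooth and affine. Put
\[
\mathcal N:=\bigl(\OO(Y_f)[s]\,\omega f^s\bigr)\otimes_{\D_{Y_f}}\D_{Y_f\to W},\qquad\mathbf m:=\omega f^s\otimes1,
\]
where $\D_{Y_f\to W}=\OO(Y_f)\otimes_{\OO(W)}\D_W$. The ideal of $Y$ kills $\mathbf m$, so $\mathbf mg$ makes sense for $g\in\OO(Y)$. A nonzero polynomial satisfying \eqref{eqtriple} exists by Bernstein's theorem for holonomic modules. Filtering $\mathcal N$ by the order of normal derivatives shows that it is a free $\mathbb C[s]$-module, with a basis containing $\mathbf m$.

For $y\in Y$, let $b_y(s)$ be the minimal polynomial of $s$ on the stalk at $y$ of
\[
\overline{\mathcal M}:=\mathbf m\D_W[s]/\mathbf mf\D_W[s].
\]
Then $b_{Y,f,\omega}=\lcm_yb_y$, and $b_y=1$ if $f(y)\neq0$. For $s_0\in\mathbb C$, put
\[
\Sigma_Y(s_0):=\{y\in Y\mid b_y(s_0)=0\}.
\]
This is the support of $\overline{\mathcal M}/(s-s_0)\overline{\mathcal M}$. Hence it is the zero set of the ideal
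\begin{equation}\label{J}
J:=\{g\in\OO(Y)\mid\mathbf mg\in\mathbf mf\D_W[s]+(s-s_0)\mathbf m\D_W[s]\}.
\end{equation}
\end{subs}

\begin{lemma}\label{basic}
The polynomial $b_y$ is independent of $W$. It is unchanged if we
\begin{enumerate}
\item replace $Y$ by an affine open neighborhood of $y$;
\item multiply $f$ or $\omega$ by a unit of $\OO(Y)$;
\item replace $(Y,f,\omega)$ by $(Y\times T,f,\omega\wedge\omega_T)$ and $y$ by a point over it, where $T$ is smooth, irreducible and affine, and $\omega_T$ is a nowhere vanishing top-degree form on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed embedding $W\subset W'$ of smooth varieties, the direct image is exact and faithful, and it takes $\mathbf m\D_W[s]$ and $\mathbf mf\D_W[s]$ to their counterparts on $W'$. So we may assume that $W$ is an affine space. Given embeddings in two affine spaces $W_1,W_2$, the embedding in $W_1\times W_2$ factors through the graph of a map $W_1\to W_2$, and also through the graph of a map $W_2\to W_1$. This proves independence of $W$, and (1) follows.

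For (2), shrink $W$ so that the unit extends to a unit $u$ on $W$. Multiplying $\omega$ by $u$ does not change $\overline{\mathcal M}$. Multiplying $f$ by $u$ twists it by the automorphism $D\mapsto u^sDu^{-s}$ of $\D_W[s]$. In (3), $\overline{\mathcal M}$ is replaced by $\overline{\mathcal M}\otimes_{\mathbb C}\OO(T)\omega_T$.
\end{proof}

\begin{lemma}\label{line}
The triple $(\mathbb A^1\times Y,\ w^Nf,\ w^{\nu-1}dw\wedge\omega)$ has $b$-function $\beta_{N,\nu}\cdot b_{Y,f,\omega}$.
\end{lemma}

\begin{proof}
Put $\mathbf e=w^{Ns+\nu-1}dw$. The module of the new triple is $\bigoplus_{k\in\mathbb Z}\mathbf ew^k\otimes\mathcal N$, graded by $k$. The operators of degree $-N$ on $\mathbb A^1$ are $\partial_w^N\,\mathbb C[w\partial_w]$, and $\mathbf ew^N\partial_w^N=(-N)^N\beta_{N,\nu}(s)\mathbf e$. Taking degree zero parts, we see that $b$ satisfies the new functional equation if and only if
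\[
b(s)\mathbf m\in\beta_{N,\nu}(s)\,\mathbf mf\D_W[s].
\]
Since $\mathbf m$ belongs to a $\mathbb C[s]$-basis of $\mathcal N$, this means that $\beta_{N,\nu}\mid b$ and $b_{Y,f,\omega}\mid b/\beta_{N,\nu}$.
\end{proof}

\begin{subs}{\bf Two criteria for roots.}
The first criterion is sufficient and the second is necessary. Let $(Y,f,\omega)$ be a triple and $s_0\in\mathbb C$.
\end{subs}

\begin{lemma}\label{suff}
Let $u\in\OO(Y)$ be a unit and $z\in\mathbb C$. For a vector field $\xi$ on $Y_f$, put
\[
\dv\xi:=\frac{\Lie_\xi\omega}{\omega}+s_0\frac{\xi(f)}f+z\frac{\xi(u)}u.
\]
Suppose that a linear map $\ell:\OO(Y_f)\to\mathbb C$ vanishes on all $\dv\xi$ and on $f\OO(Y)$, but not on $\OO(Y)$. Then $b_{Y,f,\omega}(s_0)=0$.
\end{lemma}

\begin{proof}
We may assume that $u$ is a unit on $W$. Since $\dv(g\xi)=\xi(g)+g\dv\xi$, the formula
\[
g(s)\,\omega f^s\otimes D\longmapsto\ell\bigl(g(s_0)\cdot u^{-z}D(u^z)\bigr),\qquad D\in\D_{Y_f\to W},
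\]
defines a linear form on $\mathcal N$. Write $b_{Y,f,\omega}(s)\mathbf m=\mathbf mfD(s)$ with $D(s)\in\D_W[s]$. Multiply on the right by $\varphi\in\OO(W)$ and apply this form. We get
\[
b_{Y,f,\omega}(s_0)\,\ell(\varphi)=\ell\bigl(f\cdot u^{-z}D(s_0)(\varphi u^z)\bigr)=0.
\]
Now choose $\varphi$ with $\ell(\varphi)\neq0$.
\end{proof}

\begin{lemma}\label{nec}
Let a connected reductive group $H$ act on $Y$, so that $\omega$ and $f$ are semi-invariant of weights $\chi_\omega,\chi_f\in\mathfrak h^*$. Suppose that $\Sigma_Y(s_0)$ is nonempty and is fixed pointwise by $H$. Then there is a semi-invariant $g\in\OO(Y)\setminus f\OO(Y)$ of weight $-\chi_\omega-s_0\chi_f$.
\end{lemma}

\begin{proof}
Embed $Y$ equivariantly in an $H$-module $W=W^H\oplus W'$, and let $y_1,\ldots,y_q$ be linear coordinates on $W'$. Each $\xi\in\mathfrak h$ acts on functions by a vector field $\sum a_{ij}y_i\partial_{y_j}$ tangent to $Y$.

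Let $\mathfrak n=(y_1,\ldots,y_q)\subset\OO(Y)$, and let $J$ be as in \eqref{J}. By hypothesis, $J$ is a proper ideal containing a power of $\mathfrak n$. Let $k\geq0$ be maximal with $\mathfrak n^k\not\subset J$. For $g\in\mathfrak n^k$ we have $gy_i\in J$ for all $i$. Hence $\mathbf mg\cdot\xi$ vanishes in $\overline{\mathcal M}/(s-s_0)\overline{\mathcal M}$. On the other hand, $\xi$ is tangent to $Y$, so
\[
\mathbf mg\cdot\xi=-\mathbf m\bigl(\xi(g)+(\chi_\omega+s\chi_f)(\xi)\,g\bigr).
\]
Thus $\xi(g)+\chi(\xi)g\in J$, where $\chi=\chi_\omega+s_0\chi_f$. By complete reducibility, $\mathfrak n^k$ is spanned by these elements and the semi-invariants of weight $-\chi$ that it contains. So one of the latter is not in $J$. Since $f\in J$, it is not in $f\OO(Y)$.
\end{proof}

\begin{subs}{\bf Reductive group actions.}
We use two standard results. Part (1) below is the local structure theorem \cite{BLV86,Kno94}, which does not require normality. Part (2) is a corollary of Luna's slice theorem \cite{Lun73}.
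\end{subs}

\begin{proposition}\label{structure}
Let a connected reductive group $G$ act on an irreducible affine variety $Y$.
\begin{enumerate}
\item Let $h\in\OO(Y)$ be a highest weight vector, and let $U\rtimes L$ be the Levi decomposition of the stabilizer of $\mathbb Ch$, with $L$ containing the maximal torus. There is a closed $L$-stable subvariety $S\subset Y_h$ such that the action map $U\times S\to Y_h$ is an isomorphism.
\item If $Y$ is smooth and $\OO(Y)^G=\mathbb C$, then $Y$ is a $G$-equivariant vector bundle over its closed orbit.
\end{enumerate}
\end{proposition}

\section{Proofs of Theorems \ref{ThmA} and \ref{ThmB}}

We keep the notation of \ref{defideal}. The next lemma identifies a chart of the blow-up with a localization of \eqref{BMS}.

\begin{lemma}\label{chart}
Let $b\in\mathbb C[s]$. Then $b_{Y_i,f_i,\omega}\mid b$ if and only if $\delta\,b(\theta)\,t_i^k\in\delta\cdot V^{k+1}\D$ for some $k\geq0$.
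\end{lemma}

\begin{proof}
Take $i=1$. The coordinates $t=t_1$ and $t_j/t_1$ $(j\geq2)$ identify $\{t_1\neq0\}$ with $W\times\Gm$, where $W=X\times\mathbb A^{r-1}$. In these coordinates $\theta=t\partial_t$. The degree zero part of $\D[t^{-1}]$ is $\D_W[\theta]$, so its part of positive degree is
\[
\bigcup_{k\geq0}(V^{k+1}\D)\,t^{-k}=\bigoplus_{j\geq1}t^j\D_W[\theta].
\]
Since $\delta t^j=\delta f_1^j$, the second condition of the lemma is equivalent to
\begin{equation}\label{loc}
\delta\,b(\theta)\in\delta f_1\cdot\D_W[\theta]\quad\text{in }(\iota_+\omega_X)[t^{-1}].
\end{equation}

The chart $Y_1$ is closed in $W$, and $X^\circ:=(Y_1)_{f_1}$ equals $X_{f_1}$. Over $\{t\neq0\}$, the map $\iota$ is the embedding $X^\circ\to W\times\Gm$ whose last component is $f_1$. Its transfer module is $\D_{X^\circ\to W}[\theta]$, on which a vector field $\xi$ of $X^\circ$ acts from the left by $\xi+\frac{\xi(f_1)}{f_1}\theta$. Moving the second term across the tensor product gives Malgrange's isomorphism
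\[
(\iota_+\omega_X)[t^{-1}]\simeq\bigl(\OO(X^\circ)[s]\,\omega f_1^s\bigr)\otimes_{\D_{X^\circ}}\D_{X^\circ\to W}.
\]
It is $\D_W$-linear, sends $\delta$ to $\mathbf m$, and turns $\theta$ into $s$. So \eqref{loc} is the equation \eqref{eqtriple} for $(Y_1,f_1,\omega)$.
\end{proof}

\begin{subs}{\bf Proof of Theorem \ref{ThmA}.}
Let $b=\lcm_ib_{Y_i,f_i,\omega}$. Lemma \ref{chart}, applied to $b_\fa$ with $k=0$, gives $b\mid b_\fa$.

Conversely, by the same lemma there is $k\geq1$ with $\delta\,b(\theta)t_i^k\in\delta\cdot V^{k+1}\D$ for all $i$. Every monomial $t^\alpha$ of degree $K=rk$ is divisible by some $t_i^k$. Hence $\delta\,b(\theta)t^\alpha\in\delta\cdot V^{K+1}\D$, and so $\delta\,b(\theta)t^\alpha\partial_t^\alpha\in\delta\cdot V^1\D$. From the identity
\[
\sum_{|\alpha|=K}\frac{K!}{\alpha!}\,t^\alpha\partial_t^\alpha=\theta(\theta-1)\cdots(\theta-K+1)
\]
and \eqref{BMS}, we find that $b_\fa(s)$ divides $b(s)\,s(s-1)\cdots(s-K+1)$. The roots of $b_\fa$ are negative, so $b_\fa\mid b$. \hfill$\Box$
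\end{subs}

\begin{subs}{\bf Proof of Theorem \ref{ThmB}.}
Let $B$ be the blow-up of $\fa$. By Theorem \ref{ThmA} and Lemma \ref{basic},
\begin{equation}\label{local}
b_\fa=\lcm_{y\in B}b_y,
\end{equation}
where $b_y$ may be computed from any local generator $f$ of $\fa\OO_B$ and the pull-back $\omega$ of any local generator of $\omega_X$.

(1) Let $I=\{i\mid y\in E_i\}$. Up to units, $f=\prod_{i\in I}w_i^{N_i}$ and $\omega=\prod_{i\in I}w_i^{\nu_i-1}dw$ in local coordinates $w$ at $y$. The module $\overline{\mathcal M}$ of these monomial data is pulled back from affine space by the \'etale map $w$. Repeated use of Lemma \ref{line} gives $b_y=\prod_{i\in I}\beta_{N_i,\nu_i}$.

(2) The ideal $\fa^k$ has the same blow-up, with $f$ replaced by $f^k$. Put $\mathcal M_j=\mathbf mf^j\D_W[s]$. The shift $s\mapsto s+j$ is a $\D_W$-linear automorphism of $\mathcal N$ taking $\mathbf m$ to $\mathbf mf^j$. So $s$ has minimal polynomial $b_y(s+j)$ on the stalk of $\mathcal M_j/\mathcal M_{j+1}$. Its minimal polynomial $c_y(s)$ on the stalk of $\mathcal M_0/\mathcal M_k$ is therefore divisible by each $b_y(s+j)$, $0\leq j<k$, and divides their product. The local $b$-function of $f^k$ is a scalar multiple of $c_y(ks)$. Now use \eqref{local}.

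(3) The two ideals have the same blow-up $B$. The invertible ideals $\fa\OO_B$ and $\mathfrak b\OO_B$ have the same $k$-th and $(k+1)$-st powers for large $k$, so they are equal. Again \eqref{local} applies.

(4) We have $I_{\geq d}=(x_1,\ldots,x_n)\cdot I_{\geq d-1}$. So its blow-up is obtained by blowing up the origin and then the pull-back of $I_{\geq d}$. The first blow-up has charts $\mathbb A^1\times U_i$, where $U_i$ are the standard charts of $\mathbb P^{n-1}$, with coordinates $u$. There $I_{\geq d}$ becomes $w^d\,\widetilde I|_{U_i}$ and $dx$ becomes $\pm w^{n-1}dw\wedge du$. Thus the blow-up of $I_{\geq d}$ is covered by the varieties $\mathbb A^1\times Y$, where $Y$ runs over the charts of the blow-up of $\widetilde I$. Lemma \ref{line} completes the proof. \hfill$\Box$
\end{subs}

\section{Proofs of Theorems \ref{ThmC} and \ref{ThmD}}

\begin{subs}\label{slices}{\bf Slices of the extended Rees algebra.}
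Let $X$ and $\fa$ be as in Theorem \ref{ThmC}, and let $\omega$ be a nonzero constant top-degree form on $X$. Put
\[
R:=\bigoplus_{d\in\mathbb Z}\fa^dt^{-d},\qquad\widetilde X:=\Spec R,\qquad\widetilde\omega:=\omega\wedge\frac{dt}t.
\]
Since $\widetilde X_t=X\times\Gm$, we get a triple $(\widetilde X,t,\widetilde\omega)$. Put $y_i=f_it^{-1}$. Then $\widetilde X_{y_i}=Y_i\times\Gm$, with $y_i$ as coordinate on $\Gm$, and there $t=f_i/y_i$ and $\widetilde\omega=-\omega\wedge dy_i/y_i$. Let $\widetilde X^\circ=\bigcup_i\widetilde X_{y_i}$; this is the set where some element of $R$ of positive degree is nonzero. By Theorem \ref{ThmA} and Lemma \ref{basic},
\begin{equation}\label{rootlocus}
b_\fa(s_0)=0\iff\Sigma_{\widetilde X}(s_0)\cap\widetilde X^\circ\neq\emptyset.
\end{equation}

The group $\widetilde G=G\times\Gm$ acts on $R$, where $\Gm$ has weight $d$ on $\fa^dt^{-d}$. The module $R$ is multiplicity-free, with highest weight vectors $h_\lambda t^{-d}$ for $(\lambda,d)\in\Gamma$. The algebra they span is finitely generated by the Had\v ziev-Grosshans theorem, so $\Gamma$ is a finitely generated monoid. The weights of $t$ and $\widetilde\omega$ are $(0,-1)$ and $(\kappa,0)$. The nonempty faces $Q$ of $\mathcal P$ correspond to the faces $\tau$ of the cone $\mathbb Q_{\geq0}\Gamma$ that meet $\{d>0\}$, by $Q\times\{1\}=\tau\cap\{d=1\}$. The sets $\tau$ and $Q\times\{1\}$ have the same linear span.

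Fix $Q$, $\tau$ and $(\mu,e)$, and put $h=h_\mu t^{-e}$. Then $\widetilde X_h\subset\widetilde X^\circ$. Write $P_Q\times\Gm=U\rtimes L$. Proposition \ref{structure}(1) gives $\widetilde X_h=U\times S$. We record four properties of $S$.

\smallskip
(S1) Both $t$ and $\widetilde\omega$ are $U$-invariant. So $\widetilde\omega=\omega_U\wedge\omega_S$, where $\omega_U$ is an invariant form on $U$ and $(S,t,\omega_S)$ is a triple. By Lemma \ref{basic},
\[
\Sigma_{\widetilde X}(s_0)\cap\widetilde X_h=U\times\Sigma_S(s_0).
\]
The group $L$ acts on $U$ by conjugation, so $\omega_U$ has weight $(-2\rho_Q,0)$. Hence $\omega_S$ has weight $(\kappa_Q,0)$.

(S2) We have $\OO(S)=(R_h)^U$. So the $L$-module $\OO(S)$ is multiplicity-free, and its set of highest weights is $M_Q$. The module $\OO(S_t)$ is also multiplicity-free.

(S3) Every element of $\Gamma\cap\tau$ is invertible in $M_Q$, because $(\mu,e)$ lies in the relative interior of $\tau$. Thus each $\nu$ in the group $\mathbb Z(\Gamma\cap\tau)$ is a character of $L$, and is the weight of a semi-invariant unit $u_\nu\in\OO(S)$.

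(S4) We have $U\times S_t=\{h_\mu\neq0\}\times\Gm$. So $Q$ is admissible if and only if $L$ acts transitively on $S_t$.
\end{subs}

\begin{subs}{\bf Proof of Theorem \ref{ThmC}.}
\emph{Sufficiency.} Let $Q$ be admissible, and let $(\lambda,d)\in M_Q$ satisfy (1) and (2). By (2), there are $\nu\in\mathbb Z(\Gamma\cap\tau)$ and $z\in\mathbb Q$ with
\begin{equation}\label{balance}
(\kappa_Q,0)+s_0(0,-1)+z\nu=-(\lambda,d).
\end{equation}
In particular $\chi:=(\lambda,d)$ is a character of $L$. Let $\ell:\OO(S_t)\to\mathbb C$ be the $L$-equivariant projection onto the one-dimensional constituent of weight $\chi$. Since $\chi\in M_Q$, the map $\ell$ does not vanish on $\OO(S)$. The highest weights of $t\OO(S)$ form the set $M_Q+(0,-1)$, so (1) shows that $\ell$ vanishes on $t\OO(S)$.

Define $\dv$ as in Lemma \ref{suff}, with $u=u_\nu$. For $g\in\OO(S_t)$ and $\xi\in\mathfrak l$, equation \eqref{balance} gives
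\[
\dv(g\xi)=\xi(g)-\chi(\xi)g,
\]
and this is killed by $\ell$. The variety $S_t$ is affine, and it is homogeneous by (S4). So every vector field on it is a sum of fields $g\xi$. By Lemma \ref{suff}, $\Sigma_S(s_0)\neq\emptyset$. Then $b_\fa(s_0)=0$ by (S1) and \eqref{rootlocus}.

\smallskip
\emph{Necessity.} Suppose $b_\fa(s_0)=0$. The closed set $\Sigma_{\widetilde X}(s_0)$ is $\widetilde G$-stable by Lemma \ref{basic}. By \eqref{rootlocus}, it has an irreducible component $Z$ meeting $\widetilde X^\circ$. The prime ideal of $Z$ is $\widetilde G$-stable, so it is determined by the set $F\subset\Gamma$ of weights whose highest weight vectors do not vanish on $Z$. A sum of two elements of $\Gamma$ is in $F$ if and only if both are. Hence $F=\Gamma\cap\tau$ for a face $\tau$ of the cone. As $Z$ meets $\widetilde X^\circ$, this face meets $\{d>0\}$. Let $Q$ be the corresponding face of $\mathcal P$, and use the notation of \ref{slices}.

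If a component $Z'$ of $\Sigma_{\widetilde X}(s_0)$ meets $\widetilde X_h$, then its face contains $(\mu,e)$ and hence contains $\tau$. This gives $Z\subset Z'$, so $Z'=Z$. By (S1), $\Sigma_S(s_0)=Z\cap S$, and this set is nonempty. By (S3), its coordinate ring is spanned by the units $u_\nu$. Let $H_0$ be the identity component of the common kernel in $L$ of the characters $\nu\in\mathbb Z(\Gamma\cap\tau)$. Then $H_0$ is reductive, contains $[L,L]$, and fixes $Z\cap S$ pointwise.

To prove admissibility we need one more symmetry. By Proposition \ref{structure}(2), $S_t$ is an $L$-equivariant vector bundle over its closed orbit, say of rank $q$. Let $C=\Gm$ act by scaling the fibers, so that linear functions on the fibers have weight $1$. This action commutes with $L$. By (S2), it is scalar on each irreducible constituent of $\OO(S_t)$. So it preserves $\OO(S)$, and $C$ acts on $S$. Its weights on $\OO(S)$ are nonnegative. Units on $S_t$ are constant along the fibers. Hence $C$ fixes $t$ and all $u_\nu$, and $\omega_S$ has $C$-weight $q$.

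Now apply Lemma \ref{nec} to $H=H_0\times C$. We obtain $g\in\OO(S)\setminus t\OO(S)$ that has $C$-weight $-q$, and whose weight under $\mathfrak h_0$ is the restriction of $(-\kappa_Q,s_0)$. The first property forces $q=0$, so $Q$ is admissible by (S4). Since $g$ is $[L,L]$-invariant, it is a sum of highest weight vectors of $L$ with the same $\mathfrak h_0$-weight. One of them, of weight $(\lambda,d)\in M_Q$ say, is not in $t\OO(S)$. This is (1). The weight $(\lambda+\kappa_Q,d-s_0)$ vanishes on the common kernel of the $\nu$ in the Cartan subalgebra. So it lies in the span of $\tau$, which is (2). \hfill$\Box$
\end{subs}

\begin{subs}{\bf Matrices.}
Let $X$ be as in (a), (b) or (c). A vector $\lambda\in\mathbb Q^n$ stands for the weight
\[
(\lambda\,;\lambda,0^{m-n}),\qquad2\lambda,\qquad(\lambda_1,\lambda_1,\ldots,\lambda_n,\lambda_n,0^{m-2n}),
\]
respectively. For a partition $\lambda$ we have $h_\lambda=\prod_i\Delta_i^{\lambda_i-\lambda_{i+1}}$, where $\Delta_i$ is the leading principal minor or Pfaffian in $I_i$. Put $\gamma_i(\lambda):=\lambda_i+\cdots+\lambda_n$. It is known that
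\begin{equation}\label{DEP}
h_\lambda\in D_\sigma\iff\gamma_i(\lambda)\geq\gamma_i(\sigma)\text{ for all }i;
\end{equation}
see \cite{DEP80}, \cite{Abe80} and \cite{ADF80} for the three cases, and \cite{HV16} for a summary. Since $D_\sigma^d=D_{d\sigma}$, the monoid of $\fa=D_\sigma$ is
\begin{equation}\label{Gamma}
\Gamma=\{(\lambda,d)\in\mathbb Z^{n+1}\mid\lambda_1\geq\cdots\geq\lambda_n\geq0,\ \ \gamma_i(\lambda)\geq dN_i\text{ for all }i\}.
\end{equation}

Let $Q$ be a face of $\mathcal P$, and let $x=\mu/e$ lie in its relative interior. A \emph{block} is a maximal interval of indices on which $x$ is constant.
\end{subs}

\begin{lemma}\label{kappa}
The face $Q$ is admissible if and only if $x_n>0$. In that case $\kappa_Q$ is a vector in $\mathbb Q^n$ that is constant on blocks, and $\gamma_i(\kappa_Q)=c_i$ whenever $i$ is the first index of a block.
\end{lemma}

\begin{proof}
If $x_n=0$, then $\{h_\mu\neq0\}$ contains matrices of different ranks. If $x_n>0$, this set is defined by $\Delta_{p'}\neq0$ for the last index $p'$ of each block. Block Gaussian elimination then shows that it is a single $P_Q$-orbit.

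Assume $x_n>0$, and add $2\rho_Q$ to $\kappa$. The last $m-n$ coordinates in (a), and the last $m-2n$ in (c), become zero. On a block $[p,p']$ the resulting vector in $\mathbb Q^n$ has the value
\[
m+n+1-p-p',\qquad n+1-\tfrac{p+p'}2,\qquad2m+1-2p-2p',
\]
respectively. With $c_{n+1}=0$, the difference $c_i-c_{i+1}$ is $m+n+1-2i$, $n+1-i$ and $2m+1-4i$, respectively. So the value above is the mean of $c_i-c_{i+1}$ over the block. Summing over blocks gives the last assertion.
\end{proof}

\begin{subs}{\bf Proof of Theorem \ref{ThmD}.}
Let $Q$ be admissible, and put $I=\{i\mid\gamma_i(x)=N_i\}$. The monoid $M_Q$ is defined in $\mathbb Z^{n+1}$ by those inequalities of \eqref{Gamma} that are equalities at $(x,1)$. The span of $Q\times\{1\}$ is defined by the corresponding equations. Put $j_i=\gamma_i(\lambda)-dN_i$. The conditions of Theorem \ref{ThmC} on $(\lambda,d)\in\mathbb Z^{n+1}$ now say that $\lambda$ is constant on blocks, that
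\begin{equation}\label{cond}
j_i\geq0\quad\text{and}\quad s_0=-\frac{\gamma_i(\kappa_Q)+j_i}{N_i}\qquad\text{for all }i\in I,
\end{equation}
and that $j_i<N_i$ for some $i\in I$.

Suppose these conditions hold. We claim that this last $i$ can be taken to be the first index of a block. If it is not, then $p<i\leq p'$ for a block $[p,p']$. Set $\gamma_{n+1}=N_{n+1}=j_{n+1}=0$. On $[p,p'+1]$, the function $k\mapsto\gamma_k(x)-N_k$ is nonnegative, and it is concave because its successive differences are $\sigma_k-x_p$. It vanishes at the interior point $i$, so it vanishes identically. Hence $\sigma$ is constant on $[p,p']$, and $p,p'+1\in I\cup\{n+1\}$. The function $k\mapsto j_k-N_k$ is then affine on $[p,p'+1]$. It is negative at $i$, so it is negative at an endpoint. That endpoint is not $n+1$, and the claim follows.

For such an $i$, Lemma \ref{kappa} and \eqref{cond} give $s_0=-(c_i+j_i)/N_i$ with $0\leq j_i<N_i$. If $\sigma_i=\sigma_n$, then $\gamma_i(x)=(n-i+1)\sigma_n$ and $x_n\geq\sigma_n$ force $x_i=\cdots=x_n$. So $\lambda_i=\cdots=\lambda_n$, and $e_i$ divides $j_i$. Thus every root is in the stated set.

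Conversely, fix $i$ and $j$ with $0\leq j<N_i$ and $e_i\mid j$. We construct a point $x\in\mathcal P$ with $x_n>0$, let $Q$ be the face containing $x$ in its relative interior, and take $d=0$. In both cases below, $x_1>\cdots>x_{i-1}$ are chosen large.
\begin{enumerate}
\item Suppose $\sigma_i>\sigma_n$. Choose rational numbers $x_i>\cdots>x_n$ with sum $N_i$, all close to $N_i/(n-i+1)$. For $k>i$, the mean of $\sigma_k,\ldots,\sigma_n$ is smaller than this number, so $\gamma_k(x)>N_k$. Thus $I=\{i\}$ and every block is a single index. Take $\lambda_i=j$ and all other entries zero.
\item Suppose $\sigma_i=\sigma_n$. Take $x_i=\cdots=x_n=\sigma_n$. Then $I=[i,n]$, and this interval is a block. Take $\lambda_i=\cdots=\lambda_n=j/e_i$ and all other entries zero.
\end{enumerate}
In both cases $j_i=j<N_i$, and \eqref{cond} holds with $s_0=-(c_i+j)/N_i$. This determines the roots of $b_{D_\sigma}$.

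Finally, consider case (a), and let $J_\sigma\subset D_\sigma$ be the ideal generated by $V_\sigma$. By Theorem \ref{ThmB}(3), it suffices to show that $J_\sigma^k=D_\sigma^k$ for $k\gg0$. Both ideals are generated in degree $k|\sigma|$. By \eqref{DEP}, $D_\sigma^k$ consists in that degree of the $V_\lambda$ with $\lambda\leq k\sigma$ in the dominance order. On restriction to an $n\times n$ submatrix, $V_\lambda$ becomes the space of matrix coefficients of the Schur module $S_\lambda\mathbb C^n$. So $J_\sigma^k$ consists in that degree of the $V_\lambda$ with $S_\lambda\mathbb C^n\subset(S_\sigma\mathbb C^n)^{\otimes k}$.

Let $X_\sigma$ be the closure of the image of $\mathrm{SL}_n$ in $\mathbb P(\mathrm{End}\,S_\sigma\mathbb C^n)$. The second set of partitions indexes the constituents of the degree $k$ part of the homogeneous coordinate ring of $X_\sigma$. The first indexes the constituents of the space of sections of $\OO(k)$ on the normalization of $X_\sigma$; see \cite[\S1.3 and \S2]{BGMR11}. By \cite[Theorem A]{BGMR11}, $X_\sigma$ is normal, since $\mathrm{SL}_n$ is simply laced. Hence the two sets agree for $k\gg0$. \hfill$\Box$
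\end{subs}

\end{document}
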